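\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Ex}{Example}
\newcommand{\pf}{\noindent{\it Proof:\ \ }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\p}{\partial}
\numberwithin{equation}{section}

\title{Finite energy in rigid special geometry:\\
hyper-K\"ahler manifolds beyond dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that a simply connected complete noncompact hyper-K\"ahler manifold
of dimension $4n\ge 8$ with finite scale invariant energy $\int |R|^{2n}$ is
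flat. More precisely, if a complete noncompact hyper-K\"ahler manifold of
dimension $4n\ge 8$ has no flat local factor, then the energy of a ball of
large radius $r$ is at least $c\log r$, with $c>0$. The Calabi metrics show
that this rate is optimal. Nothing is assumed about volume growth, topology or
pointwise behaviour of the curvature. The proof rests on a local form of the
Hitchin--Sawon identity, with a constant depending only on the dimension. It
applies also to hyperholomorphic connections. In particular, the metrics which
the r-map and the c-map produce from a cubic polynomial in $n$ variables can be
corrected to complete noncompact locally irreducible hyper-K\"ahler metrics of
finite energy only if $n=1$.
\end{abstract}

\tableofcontents

\section*{Introduction}
The scalar fields of rigid vector multiplets take values in an {\it affine
special real} manifold in five space-time dimensions, in an {\it affine special
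K\"ahler} manifold in four, and in a {\it hyper-K\"ahler} manifold in three.
Dimensional reduction leads from the first geometry to the second by the
{\it r-map}, which Alekseevsky and Cort\'es constructed intrinsically
\cite{AC}, and from the second to the third by the {\it c-map} \cite{CFG}. In
this way a cubic polynomial in $n$ variables defines a hyper-K\"ahler metric in
dimension $4n$.

In positive definite signature these constructions never give a complete curved
metric, since a complete special K\"ahler manifold is flat \cite{Lu}. The same
fact is behind the non-existence theorem which concludes \cite{AC}. The metrics
serve instead as {\it models at infinity}, which have to be corrected in the
interior. For $n=1$ this works very well. The polynomial $x^3$, for example,
gives the asymptotic geometry of the Tian--Yau metrics \cite{TY,HSVZ}. These
belong to the following class.

\begin{Def}
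The {\sf energy} of a hyper-K\"ahler manifold $(X,g)$ of dimension $4n$ with
curvature tensor $R$ is the scale invariant integral $\int_X|R|^{2n}$. A
{\sf gravitational instanton} is a complete noncompact hyper-K\"ahler manifold
of finite energy.
\end{Def}

In dimension four Sun and Zhang \cite{SZ} proved that every non-flat
gravitational instanton has one of six types of asymptotic geometry; see also
\cite{K,CC}. An essential input is the four-dimensional estimate of Cheeger and
Tian \cite{CT}, by which finite energy implies quadratic decay of the
curvature. In higher dimensions the case of Euclidean volume growth is well
understood: finite energy then implies that the metric is ALE \cite{BKN}, and
the ALE metrics on crepant resolutions of isolated quotient singularities have
full special unitary holonomy \cite[Chapter~8]{J}. However, five of the six
four-dimensional types have smaller volume growth. So do the models coming from
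cubic polynomials, and these have finite energy over closed subcones for every
$n$, see Example~\ref{qEx}. It is therefore natural to look for collapsed
gravitational instantons in higher dimensions.

We show that there are no locally irreducible ones, collapsed or not. If $X$ is
a complete noncompact hyper-K\"ahler manifold of dimension $4n\ge 8$ whose
universal covering has no flat factor, then its geodesic balls $B_r$ satisfy
\[
\liminf_{r\to\infty}\ \frac{1}{\log r}\int_{B_r}|R|^{2n}>0,
\]
see Theorem~\ref{mainThm}. For Calabi's metric on $T^*\bC P^n$ the left-hand
side is finite. It follows that $\bH^n$ is the only simply connected
gravitational instanton of dimension $4n\ge 8$, see Corollary~\ref{instCor}.
This is a feature of the holonomy group $\mathrm{Sp}(n)$, because ALE
Calabi--Yau manifolds have finite energy and exist in all complex dimensions
$\ge 2$. The same estimate holds for the curvature of hyperholomorphic
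connections, see Corollary~\ref{gaugeCor}.

The proof uses the nonnegative endomorphism field $A_R$ obtained by contracting
$R$ with itself over three indices. It corresponds to a $\p$-closed
$(2,0)$-form, which is essentially the Rozansky--Witten form of the theta graph
\cite{RW}. On a compact irreducible manifold this form is cohomologous to a
multiple of the holomorphic symplectic form. Hence the integral of its $n$-th
power is a universal multiple of $\vol(X)^{1-n}(\int|R|^2)^n$. This is one of
the steps in the formula of Hitchin and Sawon \cite{HS}, which is the closest
predecessor of our result. The factor $\vol(X)^{1-n}$ suggests that infinite
volume is incompatible with small curvature at infinity as soon as $n\ge 2$.
Our main step is a version of this identity for balls, see
Theorem~\ref{localThm}. Its error terms involve only integral norms, and its
constant is not affected by collapse.

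Positive $\p$-closed $(2,0)$-forms were studied by Alesker and Verbitsky
\cite{AV,V}. Our integration by parts is of the kind introduced by Chern,
Levine and Nirenberg \cite{CLN}. The idea of making a nonnegative tensor
positive by the heat flow is taken from the work of Ni and Tam \cite{NT} on
K\"ahler manifolds of nonnegative bisectional curvature.

\section{Closed quaternionic Hermitian tensors}
Let $(X,g,I,J,K)$, $K=IJ$, be a connected hyper-K\"ahler manifold of real
dimension $4n$ with positive definite metric. We denote by $D$ the Levi-Civita
connection and by $dv$ the volume form. Recall that $g$ is Ricci-flat. Types of
vectors and forms, as well as the operator $\p$, refer to $I$. The form
\[ \Omega=g(J\cdot,\cdot)+i\,g(K\cdot,\cdot) \]
is parallel and of type $(2,0)$, and $\Omega(x,y)=2g(Jx,y)$ for vectors $x,y$
of type $(1,0)$.

The following example motivates the problem. It is not used in the proofs.

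\begin{Ex}\label{qEx}
{\rm
Let $h=\frac16S_{ijk}x^ix^jx^k$ be a cubic form on $\bR^n$ with symmetric
integer coefficients $S_{ijk}$. Let $M$ be an open cone on which the Hessian
$(h_{ij})$ is positive definite, so that $M$ is an affine special real
manifold. Up to normalisation, the r-map followed by the c-map gives the metric
\[
g=h_{ij}(dx^idx^j+dy^idy^j+dz^idz^j)+h^{ij}\theta_i\theta_j,\qquad
\theta_i=dt_i+S_{ijk}\,y^jdz^k,
\]
on $M\times\bR^{3n}$. Its K\"ahler forms are
$dx^i\wedge\theta_i+h_{ij}\,dy^i\wedge dz^j$ and the two forms obtained by
permuting $dx,dy,dz$ cyclically. They are closed by the symmetry of $S$. A
nilpotent group of isometries acts simply transitively on the fibres over $M$,
and we divide by its integer lattice.

The map $(x,y,z,t)\mapsto(\lambda x,\lambda y,\lambda z,\lambda^2t)$ multiplies
$g$ by $\lambda^3$. Thus $|R|$ is a function of $x$ which is homogeneous of
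degree $-3$, while the volume density $\det(h_{ij})$ has degree $n$. If
$M'\subset M$ is a cone over a compact subset of the unit sphere, then the
region over $M'\cap\{|x|\ge 1\}$ has energy
$\mathrm{const}\cdot\int_1^\infty s^{-4n-1}ds<\infty$. For $n=1$ this region is
a whole end.
}
\end{Ex}

Let $\cE$ be the bundle of symmetric endomorphisms of $TX$ which commute with
$I$, $J$ and $K$. The formula
\[ \Omega_A=\Omega(A\,\cdot,\cdot) \]
defines an injective parallel bundle map $\cE\to\Lambda^{2,0}$. For
$A\in\cE_x$ the space $T_xX$ is an orthogonal sum of $n$ quaternionic lines on
which $A$ acts by real numbers $\lambda_1,\ldots,\lambda_n$. We denote by
$\sigma_k(A)$ their $k$-th elementary symmetric function. By the minimax
principle,
\begin{equation}\label{monEqu}
0\le A'\le A\quad\Longrightarrow\quad 0\le\sigma_k(A')\le\sigma_k(A).
\end{equation}
If $\Omega_j$ is the component of $\Omega$ along the $j$-th line, then
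$\Omega_j^2=0$ and $\Omega_A=\sum\lambda_j\Omega_j$. Therefore
$\binom nk\Omega_A^k\wedge\Omega^{n-k}=\sigma_k(A)\,\Omega^n$, that is,
\begin{equation}\label{sigmaEqu}
\Omega_A^k\wedge\Phi_k=\sigma_k(A)\,dv,
\end{equation}
where $\Phi_k$ is a universal constant multiple of
$\Omega^{n-k}\wedge\bar\Omega^n$. The form $\Phi_k$ is parallel and of type
$(2n-2k,2n)$.

\begin{Def}
A smooth section $A$ of $\cE$ is called {\sf closed} if $\p\Omega_A=0$. Its
{\sf span} $W_A$ is the smallest parallel subbundle of $TX$ which contains the
image of $A$ at every point.
\end{Def}
The span is generated by the parallel translates of the vectors in the image of
$A$. It is invariant under $I,J,K$, so its rank is divisible by four.

\begin{Prop}\label{closedProp}
Let $F$ be a two-form on $X$ with values in a Euclidean vector bundle with
metric connection $\nabla$. Assume that $d^\nabla F=0$ and that
$F(L\cdot,L\cdot)=F$ for $L=I,J,K$. Then
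\[ g(A_Fx,y)=\sum_i\langle F(x,e_i),F(y,e_i)\rangle, \]
where $(e_i)$ is an orthonormal basis, defines a closed nonnegative section
$A_F$ of $\cE$ with $|A_F|\le|F|^2:=\sum_{i,j}|F(e_i,e_j)|^2$. Its kernel
consists of the vectors $x$ with $F(x,\cdot)=0$.
\end{Prop}

\pf The endomorphism $A_F$ is symmetric and nonnegative, with the stated kernel
and with trace $|F|^2$. This gives the bound on its norm. It commutes with $L$,
because $F(Lx,e_i)=-F(x,Le_i)$ and $(Le_i)$ is again an orthonormal basis.

We extend all tensors complex multilinearly. Let $x,y,z$ be of type $(1,0)$.
Then
\[
\Omega_{A_F}(x,y)=2g(A_FJx,y)=-2\sum_i\langle F(x,Je_i),F(y,e_i)\rangle
\]
and hence
\[
-\tfrac12(D_z\Omega_{A_F})(x,y)
=\sum_i\langle(\nabla_zF)(x,Je_i),F(y,e_i)\rangle
+\sum_i\langle F(x,Je_i),(\nabla_zF)(y,e_i)\rangle .
\]
For any vector $w$ the form $\nabla_wF$ is of type $(1,1)$, so
$(\nabla_wF)(z,x)=0$. The equation $(d^\nabla F)(z,x,w)=0$ therefore reads
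$(\nabla_zF)(x,w)=(\nabla_xF)(z,w)$. Thus the first sum is symmetric in $z,x$
and the second one in $z,y$. The alternation over $x,y,z$ vanishes, which means
that $\p\Omega_{A_F}=0$. \qed

\begin{Cor}\label{curvCor}
The curvature tensor defines a closed nonnegative section $A_R$ of $\cE$. The
orthogonal complement of its span is the distribution induced by the flat
factor of the local de Rham decomposition.
\end{Cor}

\pf The curvature endomorphisms commute with $I,J,K$. By pair symmetry and the
second Bianchi identity, $R$ satisfies the assumptions of the proposition. The
bundle $W_{A_R}^\perp$ is the largest parallel subbundle contained in
$\ker A_R$. Again by pair symmetry, it is the largest parallel subbundle on
which all curvature endomorphisms vanish. This is the flat factor. \qed

\section{The heat flow on a complete hyper-K\"ahler manifold}
From now on $X$ is complete. We fix a point $o\in X$, denote by $B_r$ the open
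ball of radius $r$ about $o$ and put $V(r)=\vol(B_r)$. The letter $C$ stands for
positive constants which depend only on $n$, and $\|\cdot\|_k$ is the norm of
$L^k(X)$.

Let $P_t=e^{-tD^*D}$ be the heat semigroup on functions and tensor fields. If
$s$ is smooth with compact support, then $P_ts$ is smooth on
$[0,\infty)\times X$. We shall use four standard facts. None of them requires a
bound on the full curvature tensor.
\begin{itemize}
\item[(a)] Since $\mathrm{Ric}=0$, the manifold is stochastically complete. On
functions $P_t$ is a contraction of every $L^q$, $1\le q\le\infty$, and a
subsolution $w$ of the heat equation which is bounded on finite time intervals
satisfies $w(t,\cdot)\le P_tw(0,\cdot)$. For a tensor field $s$, the value
$(P_ts)(x)$ is the expectation of $s$ at the end of a Brownian path from $x$,
parallel transported back to $x$ along the path. See
\cite[Chapters~4 and~7]{Hs}. In particular, $|P_ts|\le P_t|s|$, the operator
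$P_t$ commutes with parallel bundle maps, and it preserves nonnegativity of
sections of $\cE$.

\item[(b)] Let $v\in T_xX$ and $t>0$. The support of the law of the parallel
translate of $v$ along a Brownian path of duration $t$ contains the parallel
translates of $v$ along all piecewise smooth paths from $x$. This is the
support theorem \cite{SV} for the horizontal Brownian motion on the frame
bundle.

\item[(c)] On $(p,0)$-forms of a K\"ahler manifold the curvature term in the
Weitzenb\"ock formula involves only the Ricci tensor. With $\delta=2\p^*$ we
therefore have
\[ D^*D=\p\delta+\delta\p\qquad\mbox{on }\Lambda^{p,0}. \]
The operator $\p+\p^*$ and its powers are essentially self-adjoint \cite{Ch}.
Hence $\p P_ts=P_t\p s$ and $\delta P_ts=P_t\delta s$ for all smooth
$(p,0)$-forms $s$ with compact support.

\item[(d)] The function $\rho\mapsto\vol\,B(y,\rho)/\rho^{4n}$ is nonincreasing
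(Bishop--Gromov), and the scalar heat kernel satisfies the estimate of Li and
Yau \cite{LY}:
\[ p_t(x,y)\le\frac{C}{\vol\,B(y,\sqrt t)}\,e^{-d(x,y)^2/5t}. \]
\end{itemize}

\begin{Lem}\label{posLem}
Let $A\ge 0$ be a smooth section of $\cE$ with compact support whose span has
rank $4m$. Then $\sigma_k(P_tA)>0$ everywhere, for all $t>0$ and $1\le k\le m$.
\end{Lem}

\pf Let $v$ be in the kernel of $(P_tA)(x)$. By (a), the continuous nonnegative
function $w\mapsto g(Aw,w)$ on $TX$ has expectation zero with respect to the
law considered in (b). So it vanishes on all parallel translates of $v$. These
translates are then orthogonal to the image of $A$, which shows that
$v\perp W_A$. Thus the nonnegative endomorphism $(P_tA)(x)$ has rank at least
$4m$. \qed

The evolution equation of $DP_ts$ contains the curvature tensor. That of
$\delta P_ts$ does not, and so Bernstein's method gives a universal estimate.

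\begin{Lem}\label{gradLem}
Let $s$ be a smooth $(p,0)$-form with compact support. Then
\begin{equation}\label{bernEqu}
t\,|\delta P_ts|^2\le C\,P_t(|s|^2).
\end{equation}
In particular, $\|\delta P_ts\|_k\le Ct^{-1/2}\|s\|_k$ for all $k\ge 2$.
Moreover,
\begin{equation}\label{bern2Equ}
t\,|\delta P_ts|^2\le C\,\big(\sup P_{t/2}|s|\big)\,P_t|s| .
\end{equation}
\end{Lem}

\pf Put $s_t=P_ts$. By (a) and (c), both $s_t$ and $\delta s_t=P_t\delta s$ are
bounded solutions of the heat equation. Choose $c=c(n)$ such that
$|\delta\beta|^2\le 2c|D\beta|^2$ for all $(p,0)$-forms $\beta$. The function
$w=t|\delta s_t|^2+c|s_t|^2$ satisfies
\[
(\p_t+D^*D)w=|\delta s_t|^2-2t|D\delta s_t|^2-2c|Ds_t|^2\le 0 .
\]
So $w\le cP_t(|s|^2)$ by (a), which proves (\ref{bernEqu}). The $L^k$ estimate
follows since $P_t$ is a contraction of $L^{k/2}$. Starting the same argument
at time $t/2$, we get $t|\delta s_t|^2\le CP_{t/2}(|s_{t/2}|^2)$. Together with
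$|s_{t/2}|^2\le(\sup P_{t/2}|s|)\,P_{t/2}|s|$ this proves (\ref{bern2Equ}).
\qed

\begin{Lem}\label{farLem}
Let $s$ be a smooth $(p,0)$-form with compact support in $B_{2r}$ and put
$a=\|s\|_1/V(r)$. Then $|P_{r^2}s|\le Ca$ on $X$. For $0\le t\le r^2$ we have
\[ |P_ts|+r\,|\delta P_ts|\le Ca\qquad\mbox{on }X\setminus B_{3r}. \]
\end{Lem}

\pf Let $0<t\le r^2$ and $\rho=r/\sqrt t\ge 1$. For $y\in B_{2r}$ we have
$B_r\subset B(y,3r)$, so $\vol\,B(y,\sqrt t)\ge(3\rho)^{-4n}V(r)$ by (d). The
heat kernel estimate gives
\[
P_t|s|\le C\rho^{4n}a\quad\mbox{on }X,\qquad
P_t|s|\le C\rho^{4n}e^{-\rho^2/5}a\quad\mbox{on }X\setminus B_{3r}.
\]
This proves the assertions about $P_ts$. By (\ref{bern2Equ}) and the first
estimate at time $t/2$, we have on $X\setminus B_{3r}$
\[ r^2|\delta P_ts|^2\le C\rho^{8n+2}e^{-\rho^2/5}a^2\le Ca^2. \]
The case $t=0$ is trivial. \qed

\section{A local Hitchin--Sawon inequality}

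\begin{Th}\label{localThm}
Let $X$ be a complete hyper-K\"ahler manifold of dimension $4n$, let $A\ge 0$
be a closed section of $\cE$ and let $k$ be an integer with $2\le k\le n$. Let
$\varphi:X\to[0,1]$ be a smooth function with compact support in $B_r$. Then,
for $0\le\tau\le r^2$,
\[
\int_{B_r}\sigma_k\big(P_\tau(\varphi A)\big)\le
C\left(\int_{B_{5r}\setminus B_r}|A|^k
+V(r)^{1-k}\Big(\int_{B_r}|A|\Big)^k
+\frac{\sqrt\tau}{r}\int_{B_{5r}}|A|^k\right),
\]
where $C$ depends only on $n$.
\end{Th}

\pf Put $\alpha=\Omega_A$ and
\[
\varepsilon=\|\alpha\|_{L^k(B_{5r}\setminus B_r)}
+V(r)^{\frac1k-1}\|\alpha\|_{L^1(B_r)} .
\]
Choose smooth functions $\chi',\psi,\chi:X\to[0,1]$, with gradients bounded by
$2/r$, which are equal to $1$ on $B_r$, $B_{3r}$, $B_{4r}$ and have compact
support in $B_{2r}$, $B_{4r}$, $B_{5r}$, respectively.

The form $P_T(\chi\alpha)$ is not $\p$-closed, because of the cut-off. We
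correct it as follows. For $0\le T\le r^2$ let
\[
\xi_T=\int_0^T\delta P_t(\chi\alpha)\,dt,\qquad
\beta_T=\int_0^T\delta P_t(\p\chi\wedge\alpha)\,dt .
\]
We have $\p(\chi\alpha)=\p\chi\wedge\alpha$. Integrating the heat equation and
using (c), we obtain
\begin{equation}\label{gammaEqu}
\gamma_T:=P_T(\chi\alpha)+\beta_T=\chi\alpha-\p\xi_T .
\end{equation}
So $\gamma_T$ is a smooth $(2,0)$-form which is $\p$-closed on $B_{4r}$. By
Lemma~\ref{gradLem},
\begin{equation}\label{betaEqu}
\|\beta_T\|_k\le C\,\frac{\sqrt T}{r}\,
\|\alpha\|_{L^k(B_{5r}\setminus B_r)}\le C\varepsilon .
\end{equation}

Let $U=B_{4r}\setminus B_{3r}$. We claim that, for $0\le T\le r^2$,
\begin{equation}\label{threeEqu}
\|\gamma_T\|_{L^k(U)}\le C\varepsilon,\qquad
\|\xi_T\|_{L^k(U)}\le Cr\varepsilon,\qquad
\|\gamma_{r^2}\|_{L^k(B_{4r})}\le C\varepsilon .
\end{equation}
To see this, write $\chi\alpha=\alpha'+\alpha''$ with $\alpha'=\chi'\alpha$.
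The form $\alpha''=(\chi-\chi')\alpha$ vanishes outside
$B_{5r}\setminus B_r$, so $\|\alpha''\|_k\le\varepsilon$. Hence
$\|P_T\alpha''\|_k\le\varepsilon$ and, by Lemma~\ref{gradLem},
\[ \int_0^T\|\delta P_t\alpha''\|_k\,dt\le Cr\varepsilon . \]
To $\alpha'$ we apply Lemma~\ref{farLem}. By H\"older's inequality and
$V(4r)\le CV(r)$, the number $a=\|\alpha'\|_1/V(r)$ satisfies
$aV(4r)^{1/k}\le C\varepsilon$. Therefore
\[
\|P_T\alpha'\|_{L^k(U)}\le C\varepsilon,\quad
\int_0^T\|\delta P_t\alpha'\|_{L^k(U)}\,dt\le Cr\varepsilon,\quad
\|P_{r^2}\alpha'\|_{L^k(B_{4r})}\le C\varepsilon .
\]
These estimates and (\ref{betaEqu}) prove (\ref{threeEqu}).

Now we compare the times $\tau$ and $r^2$. On $B_{4r}$ it follows from
(\ref{gammaEqu}) that
\[
\gamma_\tau^k-\gamma_{r^2}^k=\p\zeta,\qquad
\zeta=(\xi_{r^2}-\xi_\tau)\wedge
\sum_{i=0}^{k-1}\gamma_\tau^i\wedge\gamma_{r^2}^{k-1-i} .
\]
The form $\psi\,\zeta\wedge\Phi_k$ has compact support and type $(2n-1,2n)$,
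and on forms of this type $d=\p$. Stokes' theorem yields
\[
\int_X\psi\,\gamma_\tau^k\wedge\Phi_k
=\int_X\psi\,\gamma_{r^2}^k\wedge\Phi_k
-\int_U\p\psi\wedge\zeta\wedge\Phi_k .
\]
By (\ref{threeEqu}) and H\"older's inequality,
$\|\zeta\|_{L^1(U)}\le Cr\varepsilon^k$. Since $|d\psi|\le 2/r$, we conclude
that
\begin{equation}\label{keyEqu}
\Big|\int_X\psi\,\gamma_\tau^k\wedge\Phi_k\Big|\le C\varepsilon^k .
\end{equation}

It remains to remove the correction $\beta_\tau$. We have
$\|P_\tau(\chi\alpha)\|_k\le\|\alpha\|_{L^k(B_{5r})}$. Expanding the $k$-th
power of $\gamma_\tau=P_\tau(\chi\alpha)+\beta_\tau$ and using the first
inequality in (\ref{betaEqu}), we get
\[
\big\|\gamma_\tau^k-(P_\tau(\chi\alpha))^k\big\|_1
\le C\,\frac{\sqrt\tau}{r}\int_{B_{5r}}|\alpha|^k .
\]
By (a), $P_\tau(\chi\alpha)=\Omega_{P_\tau(\chi A)}$. So (\ref{sigmaEqu}) and
(\ref{keyEqu}) imply
\[
\int_X\psi\,\sigma_k\big(P_\tau(\chi A)\big)
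\le C\varepsilon^k+C\,\frac{\sqrt\tau}{r}\int_{B_{5r}}|A|^k .
\]
Finally, $0\le P_\tau(\varphi A)\le P_\tau(\chi A)$ by (a), and the theorem
follows from (\ref{monEqu}). \qed

Taking $\tau=0$ and letting $\varphi$ increase to $1$ on $B_r$, we obtain:

\begin{Cor}\label{localCor}
Every ball in a complete hyper-K\"ahler manifold of dimension $4n$ satisfies,
for $k=2,\ldots,n$,
\[
\int_{B_r}\sigma_k(A_R)\le C\left(\int_{B_{5r}\setminus B_r}|R|^{2k}
+V(r)^{1-k}\Big(\int_{B_r}|R|^2\Big)^k\right).
\]
\end{Cor}

\noindent
{\bf Remark:} If $X$ is compact and $r$ exceeds its diameter, the first term on
the right disappears. If, moreover, $X$ is irreducible, the two remaining terms
agree up to a universal factor, by the cohomological argument of \cite{HS}.

\section{Growth of the energy}

\begin{Th}\label{growthThm}
Let $X$ be a complete noncompact hyper-K\"ahler manifold of dimension $4n$, let
$A\ge 0$ be a closed section of $\cE$ and let $k$ be an integer with
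$2\le k\le n$. Put
\[
\ell_k(A)=\liminf_{r\to\infty}\ \frac1{\log r}\int_{B_r}|A|^k\ \in[0,\infty].
\]
\begin{itemize}
\item[(i)] We have $\int_X\sigma_k(A)\le C\,\ell_k(A)$, where $C$ depends only
on $n$.
\item[(ii)] If the span of $A$ has rank at least $4k$, then $\ell_k(A)>0$.
\end{itemize}
\end{Th}

\pf Noncompactness enters through the growth of the volume. For every $r$ there
is a point $z$ at distance $2r$ from $o$. The ball $B(z,r)$ lies in
$B_{5r}\setminus B_r$, and by (d) its volume is at least
$3^{-4n}\vol\,B(z,3r)\ge 3^{-4n}V(r)$. Hence
\begin{equation}\label{revEqu}
V(r)\le q^2\,V(5r),\qquad q:=(1+3^{-4n})^{-1/2}\in(\tfrac15,1).
\end{equation}
Put $r_j=5^j$ and
\[
e_{-1}=\int_{B_1}|A|^k,\qquad
e_i=\int_{B_{r_{i+1}}\setminus B_{r_i}}|A|^k\quad(i\ge 0).
\]
We estimate the three terms in Theorem~\ref{localThm} for $r=r_j$, $j\ge 0$,
and $0\le\tau\le 1$. The first one is $e_j$. For the second one we apply
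H\"older's inequality on each annulus. Since $1-\frac1k\ge\frac12$,
(\ref{revEqu}) gives
\[
V(r_j)^{\frac1k-1}\int_{B_{r_j}}|A|
\le\sum_{i=-1}^{j-1}\Big(\frac{V(r_{i+1})}{V(r_j)}\Big)^{1-\frac1k}e_i^{1/k}
\le\sum_{i=-1}^{j-1}q^{j-1-i}e_i^{1/k}.
\]
The weights $q^{j-1-i}$ have sum at most $(1-q)^{-1}$. By Jensen's inequality
the $k$-th power of the last expression is therefore at most
$C\sum_{i<j}q^{j-i}e_i$. The third term is at most
$5^{-j}\sum_{i\le j}e_i\le 5\sum_{i\le j}q^{j-i}e_i$.

Fix $\tau\in[0,1]$, a compact set $Z\subset X$ and a smooth function
$\varphi:X\to[0,1]$ with compact support. Let $j_0\ge 0$ be such that
$B_{r_{j_0}}$ contains $Z$ and the support of $\varphi$. Then
Theorem~\ref{localThm} shows that
\[
c_0:=\int_Z\sigma_k\big(P_\tau(\varphi A)\big)
\le C\sum_{i=-1}^jq^{j-i}e_i\qquad\mbox{for all }j\ge j_0 .
\]
Summing over $j_0\le j<N$, we get
\[ (N-j_0)\,c_0\le C\sum_{i=-1}^{N-1}e_i=C\int_{B_{r_N}}|A|^k . \]
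For $r_N\le r<r_{N+1}$ we have $\log r\le(N+1)\log 5$, so $c_0\le C\ell_k(A)$.
As $Z$ was arbitrary,
\begin{equation}\label{finalEqu}
\int_X\sigma_k\big(P_\tau(\varphi A)\big)\le C\,\ell_k(A).
\end{equation}

To prove (i), take $\tau=0$ and let $\varphi$ increase to $1$. For (ii), note
that $W_A$ is generated by the parallel translates of finitely many vectors in
the image of $A$. If $\varphi=1$ at their base points, then
$W_{\varphi A}=W_A$. For such $\varphi$ and $\tau=1$ the left-hand side of
(\ref{finalEqu}) is positive, by Lemma~\ref{posLem}. \qed

We can now prove the main result.

\begin{Th}\label{mainThm}
Let $X$ be a complete noncompact hyper-K\"ahler manifold of dimension $4n$.
Write its universal covering as $Y\times\bH^{n-m}$, where $Y$ has no flat de
Rham factor. Then
\[ \liminf_{r\to\infty}\ \frac1{\log r}\int_{B_r}|R|^{2k}>0 \]
for every integer $k$ with $2\le k\le m$. In particular, if $m=n\ge 2$, then the
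energy of $B_r$ grows at least like $\log r$.
\end{Th}

\pf By Corollary~\ref{curvCor} the section $A_R$ is closed and nonnegative, and
its span has rank $4m$. Since $|A_R|\le|R|^2$, the claim follows from
Theorem~\ref{growthThm} (ii). \qed

\begin{Cor}\label{instCor}
The universal covering of a gravitational instanton of dimension $4n\ge 8$ has
a flat factor. In particular, no gravitational instanton of dimension $4n\ge 8$
has holonomy group $\mathrm{Sp}(n)$, and the only simply connected one is
$\bH^n$.
\end{Cor}

\pf The theorem with $k=n$ shows that $m<n$. If $X$ is simply connected, then
$X=Y\times\bH^{n-m}$ and $|R|$ is constant along the second factor, which has
infinite volume. So finite energy forces $R=0$. \qed

\begin{Ex}\label{sharpEx}
{\rm
Calabi's metric on $T^*\bC P^m$ \cite{Ca} is complete and has holonomy
$\mathrm{Sp}(m)$. It is asymptotic to a cone with smooth link, so
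$|R|=O(r^{-2})$ and $V(r)=O(r^{4m})$. Hence $\int_{B_r}|R|^{2m}=O(\log r)$, and
the rate in Theorem~\ref{mainThm} is optimal for $k=m=n$.

The product of $T^*\bC P^m$ with a flat torus of dimension $4(n-m)$ has
$R\in L^{2k}$ for all $k>m$. So the condition $k\le m$ cannot be relaxed, and
every value $m<n$ occurs for a gravitational instanton of dimension $4n$. The
condition $k\ge 2$ is also necessary, since the Eguchi--Hanson metric on
$T^*\bC P^1$ has $R\in L^2$.
}
\end{Ex}

The theorem limits the pointwise decay of the curvature in terms of the volume
growth.

\begin{Cor}\label{decayCor}
Let $X$ be as in Theorem~\ref{mainThm}, with $m\ge 2$. Then
\[ \limsup_{x\to\infty}\ V\big(d(o,x)\big)\,|R(x)|^{2m}>0 . \]
In particular, if $V(r)=O(r^a)$, then $|R|$ is not $o(r^{-a/(2m)})$.
\end{Cor}

\pf Otherwise $\int_{B_{5r}\setminus B_r}|R|^{2m}\to 0$, because
$V(5r)\le CV(r)$. Summation over annuli gives
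$\int_{B_r}|R|^{2m}=o(\log r)$, contradicting the theorem. \qed

A metric connection over $X$ is called {\sf hyperholomorphic} if its curvature
is of type $(1,1)$ for $I$, $J$ and $K$. For $n=1$ these are the anti-self-dual
connections, and non-flat ones of finite action exist in abundance.

\begin{Cor}\label{gaugeCor}
Let $X$ be a complete noncompact manifold of dimension $4n\ge 8$ with holonomy
group $\mathrm{Sp}(n)$. Let $F$ be the curvature of a non-flat
hyperholomorphic connection, or a nonzero closed real two-form which is of type
$(1,1)$ for $I$, $J$ and $K$. Then
\[
\liminf_{r\to\infty}\ \frac1{\log r}\int_{B_r}|F|^{2k}>0
\qquad\mbox{for }k=2,\ldots,n .
\]
\end{Cor}

\pf By Proposition~\ref{closedProp}, $A_F$ is closed, nonnegative and not
identically zero. Its span is $TX$, since the holonomy representation is
irreducible. Now apply Theorem~\ref{growthThm} (ii). \qed

\noindent
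{\bf Remark:} The conical regions of Example~\ref{qEx} have finite energy. By
Theorem~\ref{mainThm}, a complete noncompact manifold with holonomy
$\mathrm{Sp}(n)$, $n\ge 2$, can therefore never be assembled from a compact set
and finitely many regions whose volume form and curvature are bounded by
multiples of those of such models. The remaining part must reach to infinity
and carry infinite energy.

Two questions are left open here. We do not prove that the positive constant in
Theorem~\ref{mainThm} has a lower bound depending only on $n$, nor that
logarithmic growth of the energy characterises Calabi's metric.

\end{document}
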